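\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,a4wide}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{definition}[thm]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\A}{\mathbb A}
\newcommand{\bG}{\mathbf G}
\newcommand{\bX}{\mathbf X}
\newcommand{\cK}{\mathcal K}
\newcommand{\cC}{\mathcal C}
\newcommand{\fg}{\mathfrak g}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\covol}{covol}
\DeclareMathOperator{\Lie}{Lie}

\begin{document}
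\title{Arithmetic quantum unique ergodicity for $SL_n(\mathbb Z)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove, for every $n$, that the $L^2$-mass of Hecke--Maass cusp forms on $SL_n(\Z)\backslash SL_n(\R)/SO(n)$ equidistributes as the eigenvalue tends to infinity. No condition is placed on the spectral parameters. The result extends to arbitrary vectors in cuspidal representations of level one, including cohomological ones, with one direction of infinitesimal characters excluded when $n$ is even.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

\subsection{Background and motivations}
Rudnick and Sarnak \cite{RS} conjectured that Laplace eigenfunctions on a compact negatively curved manifold equidistribute at high energy. Lindenstrauss \cite{Li} proved this for Hecke eigenfunctions on compact congruence surfaces. On the modular surface his argument left open the escape of mass to the cusp, which Soundararajan \cite{So} then excluded. Holowinsky and Soundararajan \cite{HS} proved the analogue for holomorphic forms of large weight.

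Silberman and Venkatesh \cite{SV1} posed the problem for locally symmetric spaces of higher rank. The basic example is
\[
Y=X/SO(n),\qquad X=SL_n(\Z)\backslash SL_n(\R).
\]
In \cite{SV2} they solved it for Hecke eigenfunctions on the compact quotients attached to division algebras of prime degree, when the spectral parameters tend to infinity in a regular direction. For prime $n$ and regular directions, Shem-Tov \cite{Sh} showed that every limit on $Y$ is a multiple of the volume, possibly zero. Anantharaman and Silberman \cite{AS} did without Hecke operators and allowed composite $n$. They obtained a Haar component, again on compact quotients and in regular directions, and noted that their method does not reach $SL_n(\Z)$.

Three difficulties thus remained on $Y$. Mass may escape to the cusps. It may concentrate on closed orbits of intermediate subgroups. Finally, in a singular direction the microlocal lift \cite{Si} may be invariant under only a one-parameter group, so that the measure classification of \cite{EKL} does not apply. This paper resolves all three for Hecke eigenfunctions.

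\subsection{Equidistribution of cusp forms}
Let $dx$ and $dy$ be the invariant probability measures on $X$ and $Y$.

\begin{thm}\label{t:maass}
Let $n\ge2$, and let $\psi_j$ be $L^2$-normalized Hecke--Maass cusp forms on $Y$ whose Laplace eigenvalues tend to infinity. Then for every bounded continuous function $f$,
\[
\int_Yf\,|\psi_j|^2\,dy\longrightarrow\int_Yf\,dy .
\]
\end{thm}

Invariance under $SO(n)$ is not needed. An eigenfunction of the center of the enveloping algebra of $\fg=\mathfrak{sl}_n(\R)$ has an infinitesimal character $\nu\in\C^n/S_n$. We normalize $\nu$ to be purely imaginary for tempered Maass forms.

\begin{thm}\label{t:all}
Let $\psi_j\in L^2_{\rm cusp}(X)$ be unit vectors which are eigenfunctions of all Hecke operators and have infinitesimal characters $\nu_j$ with $\|\nu_j\|\to\infty$. If $n$ is even, assume that $\nu_j/\|\nu_j\|$ does not accumulate at $\nu_*=n^{-1/2}(1,\dots,1,-1,\dots,-1)$. Then $|\psi_j|^2dx\to dx$ weakly on $X$.
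\end{thm}

Maass forms have bounded $\operatorname{Re}\nu$, so Theorem \ref{t:maass} is a special case. For odd $n$, Theorem \ref{t:all} covers all cohomological cusp forms of level one and growing weight, and is a higher rank analogue of \cite{HS}. For $n=2$ the excluded direction is that of holomorphic forms.

\subsection{Rigidity of Hecke limits}
Write $\bG=PGL_n$, $G=\bG(\R)$ and $\Gamma=\bG(\Z)$, so that $X=\Gamma\backslash G$. Put $\mu_\psi=|\psi|^2dx$.

\begin{definition}
A \emph{Hecke limit} is a weak-$*$ limit of measures $\mu_{\psi_j}$ on $X$, where each $\psi_j$ is a bounded, $L^2$-normalized eigenfunction of all Hecke operators.
\end{definition}

No differential equation is imposed, and the bounds need not be uniform in $j$. The set of Hecke limits is closed and stable under right translation. Theorem \ref{t:all} will follow from the next statement.

\begin{thm}\label{t:rigid}
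Let $\mu$ be a Hecke limit. Suppose that $\mu$ is invariant under a non-trivial one-parameter unipotent subgroup, or under
\[
a=\exp J,\qquad J=\diag(1_k,0_{n-k}),
\]
for some $0<k<n$. Then $\mu=dx$.
\end{thm}

\subsection{The main estimates}
We prove three properties of an arbitrary Hecke limit: it has total mass one (Section \ref{s:cusp}), it gives exponentially small mass to the Bowen balls of $a$ (Section \ref{s:entropy}), and the Hecke returns of any set of positive measure generate a Zariski dense group (Section \ref{s:dense}). These feed into the low entropy theorem of Einsiedler and Lindenstrauss \cite{EL08}.

All three use Proposition \ref{p:anti}. It says that on the quotient by a rational parabolic subgroup, an approximate eigenfunction of many Hecke operators cannot be concentrated in a short range of heights. This estimate, directly or through the bound on the cusps, deals with the large rational subgroups for which the usual amplifier gives no saving.

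\begin{rem}
Several ideas come from earlier work.
\begin{itemize}
\item Using a number of primes that grows with the height, at an extremally chosen height, is Soundararajan's idea \cite{So}; see also \cite{FS}. We replace his multiplicative Fourier coefficients by the factorization of Hecke polynomials due to Andrianov and Gritsenko \cite{Gri}. Lemma \ref{l:decomp} is modeled on \cite{BZ}.
\item Deducing entropy from amplification \cite{IS} and a Diophantine lemma is the method of \cite{BL,SV2}. The count in \S\ref{s:count} is as in \cite{Mar}, and the inequality of Lemma \ref{l:rho} is the temperedness condition studied in \cite{BK}.
\item Hecke non-concentration on submanifolds goes back to \cite{RS} and was developed in \cite{ShS}. The use of Hecke recurrence in measure rigidity is from \cite{Li}. Our lift is a variant of those in \cite{SV1,Si,NV}.
\end{itemize}
Unlike \cite{AS} and \cite{Sh}, we need the Hecke operators at infinitely many primes. We obtain no rate of convergence.
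\end{rem}

\section{Background and notation regarding Hecke operators}

Implied constants depend only on $n$ unless stated otherwise.

\subsection{Lattices}
The point $\Gamma g\in X$ is identified with the homothety class of the lattice $g^{-1}\Z^n$. Put $\bX=\bG(\Q)\backslash\bG(\A)$, $K_p=\bG(\Z_p)$ and $K_f=\prod K_p$, so that $X=\bX/K_f$.

Fix a prime $p$ and let $L_0=\Z_p^n$. For a vector-valued function on the lattices of $\Q_p^n$ set
\[
T_jf(L)=p^{-j(n-j)/2}\sum_{L\subset L'\subset p^{-1}L,\ [L':L]=p^j}f(L')\qquad(0\le j\le n).
\]
We write $T_{p,j}$ when $p$ varies. In a representation of $GL_n(\Q_p)$, a vector $v$ fixed by $GL_n(\Z_p)$ is called spherical. It defines the function $gL_0\mapsto gv$, so the $T_j$ act on spherical vectors. Given eigenvalues $\lambda_j$, define $\alpha_1,\dots,\alpha_n$ by $\sum\lambda_jx^j=\prod(1+\alpha_ix)$, and put $\alpha_I=\prod_{i\in I}\alpha_i$. For representations of $\bG(\Q_p)$ we have $T_n=1$.

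For $m\in\Z^n$ let $p^m=\diag(p^{m_i})$. The lattice $gp^mL_0$ has \emph{type} $m$ relative to $gL_0$; for homothety classes, types are taken modulo constants. The sphere of type $m$ has at least $p^{\rho(m)}$ elements, where $\rho(m)=\sum_{i<j}|m_i-m_j|$. Let $S_m$ be the sum over this sphere divided by the square root of its cardinality. The $S_m$ span the commutative algebra of Hecke operators at $p$, which act as normal operators in unitary representations. In the regular representation (see \cite{Mac}),
\begin{equation}\label{e:reg}
\|T_j\|\le\binom nj,\qquad\|S_m\|\ll_m1 .
\end{equation}
Call a family of Hecke operators, indexed by $p$, \emph{bounded} if it involves a fixed finite set of types and has norm $O(1)$ in the regular representation. Products and adjoints of bounded families are bounded. The kernel $k_T$ of such an operator has $\ell^2$-norm $O(1)$, so it is $O(p^{-\rho(m)/2})$ on the sphere of type $m$.

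\subsection{Counting along reductive subgroups}\label{s:count}
Let $H\subset\bG$ be a connected reductive subgroup scheme over $\Z_p$, and $H_p=H(\Q_p)$. For a cocharacter $m$ of $H$, let $\rho_H(m)$ be the sum of its positive weights on $\Lie H$. By the Cartan decomposition, $H_pL_0$ is the union of the sets $H(\Z_p)m(p)L_0$. Each has $O(p^{\rho_H(m)})$ elements, and $O(1)$ of them have a given type. So for a bounded family $T$,
\begin{equation}\label{e:count}
|T|_H:=\sum_{L\in H_pL_0}|k_T(L)|\ll\max_mp^{\rho_H(m)-\rho(m)/2},
\end{equation}
where $m$ runs over the cocharacters of $H$ whose type occurs in $T$. Let $\tilde H$ be the preimage of $H$ in $GL_n$.

\begin{lem}\label{l:rho}
We have $\rho_H\le\rho/2$ if either condition holds over $\bar\Q_p$:
\begin{enumerate}
\item[(i)] $\tilde H$ lies in a Levi subgroup $\prod GL_{n_i}$ with all $n_i\le n/2$;
\item[(ii)] $\Lie\tilde H$ contains no matrix of rank one.
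\end{enumerate}
In case (i), $\rho_H(m)\le\rho(m)/2-1/2$ for $m$ of type $\pm(1,0,\dots,0)$ or $(1,0,\dots,0,-1)$.
\end{lem}

\begin{proof}
(i) We may take $\tilde H=\prod GL_{n_i}$. Counting $|m_i-m_j|$ as the number of half-integers between $m_i$ and $m_j$ reduces us to $m\in\{0,1\}^n$. Suppose $m$ has $b_i$ ones in the $i$th block and $b$ in all. By Cauchy--Schwarz,
\[
\rho_H(m)=\sum b_i(n_i-b_i)\le\frac n2\sum\Big(b_i-\frac{b_i^2}{n_i}\Big)\le\frac{b(n-b)}2=\frac{\rho(m)}2 .
\]
If $b=1$ or $b=n-1$, the left side is at most $n/2-1$.

(ii) A root of $H$ occurs as a weight of $\mathfrak{gl}_n$ with multiplicity at least the rank of its root vector, hence at least twice.
\end{proof}

\subsection{Covariant systems}
Let $\bG(\A_f)$, or $\bG(\Q_p)$, act on a standard Borel space $Z$. A \emph{system over $Z$} is a unitary representation on a separable Hilbert space $\cK$ together with a covariant projection-valued measure on $Z$. Bounded Borel functions on $Z$ then act on $\cK$. An example is $L^2(\bX)$ over $\bX$. Systems can be restricted to invariant subsets and pushed forward by equivariant maps. By Mackey's imprimitivity theorem, a system over a homogeneous space is induced from a unitary representation of the stabilizer.

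\section{Hecke operators on induced representations}

For $0<k<n$ let $V_k$ be the span of the first $k$ basis vectors, $P_k$ its stabilizer, and $U_k$ the unipotent radical of $P_k$. If $b\in P_k$ has diagonal blocks $b_1,b_2$, put $\delta_k(b)=|\det b_1|^{n-k}|\det b_2|^{-k}$. In \S\ref{s:poly} and \S\ref{s:tame} all groups are subgroups of $GL_n(\Q_p)$.

\subsection{The Hecke polynomial}\label{s:poly}
Let $A_j$ be the part of the sum $T_j$ over those $L'$ with $L'=L+(L'\cap V_k)$. Let $B_j$ be the part over those with $L'\cap V_k=L\cap V_k$. Put $\mathsf R_k=B_{n-k}$, and define polynomials $c_i$ by
\[
F_k(x)=\prod_{|I|=n-k}(x-\alpha_I)=\sum_ic_i(\lambda_1,\dots,\lambda_n)\,x^i .
\]

\begin{lem}\label{l:poly}
We have $T_j=\sum_{i+l=j}B_lA_i$ and $\sum_i\mathsf R_k^{\,i}\,c_i(T_1,\dots,T_n)=0$.
\end{lem}

\begin{proof}
A lattice $L'$ occurring in $T_j$, with $[L'\cap V_k:L\cap V_k]=p^i$, occurs in $B_lA_i$ once for each complement of an $i$-dimensional subspace of $L'/L$. There are $p^{il}$ complements, and $j(n-j)=i(n-i)+l(n-l)-2il$. This gives the first identity.

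The $B_l$ commute. Indeed $B_lB_{l'}$ is a sum over lattices $L'\supset L$ with $L'\cap V_k=L\cap V_k$. The multiplicity of $L'$ is the number of subgroups of $L'/L$ isomorphic to $(\Z/p)^l$ with quotient $(\Z/p)^{l'}$, and this is symmetric in $l,l'$ by duality.

Let $\mathcal B$ and $\mathcal T$ be the commutative algebras generated by the $B_l$ and by the $T_j$. The kernel of the linear map $B\otimes T\mapsto BT$ is an ideal of $\mathcal B\otimes\mathcal T$. Let $\mathcal R$ be the quotient ring. Write $B(x)=\sum B_lx^l$, and similarly $A(x)$ and $T(x)$. The series $B(x)^{-1}\otimes T(x)$ maps to $A(x)$, so over $\mathcal R$ it is a polynomial of degree at most $k$. Thus in $\mathcal R[x]$ the polynomial $T(x)$ is the product of $B(x)$ and such a polynomial. This factorization is a specialization of $\prod_{i>k}(1+\alpha_ix)\cdot\prod_{i\le k}(1+\alpha_ix)$ with indeterminate $\alpha_i$, where the top coefficient of the first factor is a root of $F_k$. The second identity follows.
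\end{proof}

\subsection{Tame and degenerate representations}\label{s:tame}
Let $\tau$ be a unitary representation of $P_k$, and $\tau^0$ its space of $P_k(\Z_p)$-fixed vectors. The spherical vectors of $\Ind(\tau\otimes\delta_k^{-s})$ are the functions
\[
f(bL_0)=\delta_k(b)^{1/2-s}\tau(b)\xi\qquad(b\in P_k,\ \xi\in\tau^0).
\]
Our operators commute with $P_k$, so they induce operators $T_j^{(s)},A_i^{(s)},B_l^{(s)}$ on $\tau^0$. Let $T'_i$ and $T''_l$ be the Hecke operators of the blocks $GL_k$ and $GL_{n-k}$ acting through $\tau$, and let $E$ be the average over $U_k(\Z_p)$. Then
\begin{equation}\label{e:AB}
A_i^{(s)}=p^{-si(n-k)}\,T'_i,\qquad B_l^{(s)}=p^{skl}\,E\,T''_l .
\end{equation}
The first formula is immediate. For the second, the lattices in $B_lf(L_0)$ with a given image modulo $V_k$ form one $U_k(\Z_p)$-orbit, of size $p^{kl}$.

Put $z_j=\diag(1_j,p^{-1}1_{n-j})$. Then $\delta_k(z_j)=p^{-e_j}$, where $e_j=\min(j,k)(n-\max(j,k))$ lies in $[1,n^2]$. By \eqref{e:AB},
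\begin{equation}\label{e:W}
\mathsf R_k^{(s)}=p^{e_ks}W,\quad\text{where $W=E\tau(z_k)$ is a contraction of $\tau^0$.}
\end{equation}

Call a unitary representation of $GL_k$ \emph{tame} if $\|T_i\|\le\binom ki$ on its spherical vectors for all $i$. Multiples of the regular representation are tame by \eqref{e:reg}. If both blocks act tamely in $\tau$, then Lemma \ref{l:poly} and \eqref{e:AB} give
\begin{equation}\label{e:tame}
\|T_j^{(s)}\|\le\binom nj\,p^{n^2|\operatorname{Re}s|}.
\end{equation}

Call a unitary representation of a standard parabolic subgroup $Q$ \emph{$j$-degenerate} if it is induced from a unitary representation $\sigma$ of $Q\cap P_j$ that is trivial on $U_j$. Suppose $\tau$ is $j$-degenerate. Induction in stages identifies the functions $f$ with the spherical vectors of $\Ind_{P_j\cap P_k}^{GL_n}(\sigma\otimes\delta_k^{-s})$. It also identifies $\tau^0$ isometrically, and independently of $s$, with the $(P_j\cap P_k)(\Z_p)$-fixed vectors of $\sigma$. The $p^{j(n-j)}$ terms of $\mathsf R_jf(L_0)$ now all equal $f(z_jL_0)$. Hence
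\begin{equation}\label{e:Z}
\mathsf R_j\text{ acts on $\tau^0$ as }p^{e_js}Z_j,\quad\text{where $Z_j=\sigma(z_j)$ is unitary.}
\end{equation}

\begin{lem}\label{l:decomp}
Every unitary representation of $P_k$ is an orthogonal sum $\tau_0\oplus\dots\oplus\tau_{n-1}$, where both blocks act tamely in $\tau_0$, and $\tau_j$ is $j$-degenerate for $j\ge1$.
\end{lem}

\begin{proof}
We prove the following by induction on $k$. If $Q\subset P_k$ is a standard parabolic subgroup containing the upper block $GL_k$, then every unitary representation of $Q$ is a sum of degenerate representations and of one in which $GL_k$ acts tamely.

The dual of the abelian normal subgroup $U_k$ is the space of linear maps $\xi:V_k\to\Q_p^n/V_k$. Splitting the spectral measure of $U_k$, we may assume that $j=\dim\ker\xi$ is constant. If $j=k$, the representation is $k$-degenerate. If $j=0$, the first invertible $k\times k$ submatrix of $\xi$ gives a $GL_k$-equivariant map to $GL_k$. By imprimitivity, $GL_k$ then acts by a multiple of its regular representation.

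Suppose $0<j<k$. The map $\xi\mapsto\ker\xi$ shows that the representation is induced from a representation $\sigma$ of $Q\cap P_j$ whose $U_k$-spectrum is carried by $\{\ker\xi=V_j\}$. As in the case $j=0$, the middle block $GL_{k-j}$ acts tamely in $\sigma$. By induction, $\sigma$ is a sum of degenerate representations and of a representation $\sigma'$ in which $GL_j$ acts tamely. Induction to $Q$ preserves $i$-degeneracy, because $U_i$ is normal in $Q\cap P_i$. The restriction of $\Ind\sigma'$ to $GL_k$ is $\Ind_{GL_k\cap P_j}^{GL_k}\sigma'$. This is tame by \eqref{e:tame}, with $(k,j)$ in place of $(n,k)$ and $s=0$. The claim follows.

Apply the claim with $Q=P_k$. To the tame summand apply the corresponding claim for the lower block, obtained by taking inverse transposes and reversing the basis.
\end{proof}

\subsection{Anti-concentration in height}
Let $\bX_k=P_k(\Q)\backslash\bG(\A)$. For $g=b\kappa$ in the adelic Iwasawa decomposition put $t(g)=\log\delta_k(b)$. This is a function on $\bX_k$, by the product formula.

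Let $\cK$ be a system over $\bX_k$. Pushing it forward to $P_k(\A_f)\backslash\bG(\A_f)$ shows that $\cK=\Ind\tau$ for a unitary representation $\tau$ of $P_k(\A_f)$. In particular $\cK^{K_f}=\tau^{P_k(\hat\Z)}$. For $g\in\bG(\A_f)$, the function $t(xg)-t(x)$ is bounded and depends only on the image of $x$ in $P_k(\A_f)\backslash\bG(\A_f)$. Twisting the action by the exponential of $-s$ times this cocycle replaces $\tau$ by $\tau\otimes\delta_k^{-s}$. Therefore
\[
e^{st}\,T_{p,j}\,e^{-st}=T_{p,j}^{(s)}\quad\text{on }\cK^{K_f}.
\]
These operators have norm $p^{O(1)}$ for $|\operatorname{Re}s|\le1$.

\begin{prop}\label{p:anti}
There are $s_0>0$ and $A\ge1$, depending only on $n$, with the following property. Let $D\ge2$, $0\le s\le s_0$, $\eps\ge0$ and $\varphi\in\cK^{K_f}$. Suppose that for all $p\le D^A$ and $0<j<n$ there are scalars with $|\lambda_{p,j}|\le p^{n^2}$ and
\[
\|(T_{p,j}^{(s)}-\lambda_{p,j})\varphi\|\le\eps\|\varphi\|.
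\]
Then for every interval $I$ of length one,
\[
\|1_I(t)\varphi\|^2\ll(D^{-1}+D^{O(1)}\eps)\,\|\varphi\|^2 .
\]
\end{prop}

\begin{proof}
Let $\|\varphi\|=1$. We choose $A$ below and put $s_0=1/(An^3)$. We write $\eps'$ for any quantity bounded by $D^{O(1)}\eps$. The vector $\varphi_\omega=e^{i\omega t}\varphi$ satisfies the same hypothesis with $s+i\omega$ in place of $s$. Majorizing $1_I$ by a Fej\'er kernel gives
\[
\|1_I(t)\varphi\|^2\ll\int_0^1|\langle\varphi_0,\varphi_\omega\rangle|\,d\omega .
\]
Put $\lambda_{p,n}=1$, and let $\Theta_p$ be the set of phases $\alpha_I/|\alpha_I|$ attached to the $\lambda_{p,j}$. Call $\omega\in[0,1]$ \emph{resonant for $p$} if $|p^{i\omega e}\theta-\theta'|\le1/D$ for some $\theta,\theta'\in\Theta_p$ and some integer $1\le e\le n^2$. For each $p$ the resonant set has measure $O(1/D)$.

\emph{Case 1: $|\lambda_{p,l}|\ge2^{n+1}p^{n^2s}$ for some $l$ and some $p\le D^A$.} Decompose $\tau|_{P_k(\Q_p)}$ by Lemma \ref{l:decomp}. All twisted Hecke operators at $p$ respect this decomposition. By \eqref{e:tame}, the component of $\varphi_\omega$ in $\tau_0$ has norm at most $\eps$. By Lemma \ref{l:poly} and \eqref{e:Z}, its component $\varphi_{\omega,j}$ in $\tau_j$ satisfies
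\[
\|F_j(p^{e_j(s+i\omega)}Z_j)\,\varphi_{\omega,j}\|\le\eps'.
\]
If $|\zeta|=1$ and $\zeta$ has distance more than $1/(2D)$ from $\Theta_p$, then $|F_j(p^{e_js}\zeta)|\ge D^{-O(1)}$. So, up to an error $\eps'$, the vector $\varphi_{\omega,j}$ lies in the spectral subspace on which $p^{i\omega e_j}Z_j$ is within $1/(2D)$ of $\Theta_p$. For non-resonant $\omega$, the subspaces for $0$ and for $\omega$ are orthogonal. Hence $|\langle\varphi_0,\varphi_\omega\rangle|\le\eps'$, which suffices.

\emph{Case 2: otherwise.} For all $p\le D^A$ we then have $|\alpha_i|\ll p^{n^2s}$. Since $\prod\alpha_i=1$, it follows that $|\alpha_I|^{\pm1}\ll D$. Put $F_{p,\omega}(x)=F_k(p^{e_k(s+i\omega)}x)$, and let $W_p$ be the contraction in \eqref{e:W}. Lemma \ref{l:poly} gives
\begin{equation}\label{e:kernel}
\|F_{p,\omega}(W_p)\varphi_\omega\|\le\eps'.
\end{equation}

Let $\omega$ be non-resonant for $p$. The roots of $F_{p,0}$ are at distance $\gg D^{-3}$ from those of $F_{p,\omega}$, so their resultant is at least a fixed power of $1/D$. Hence there is a polynomial identity
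\[
uF_{p,0}+vF_{p,\omega}=1
\]
in which the coefficients of each of the four polynomials have $\ell^1$-norm at most $B=D^c$. Here $c$ depends on $n$ but not on $A$.

Let $\Pi_{p,\omega}$ be the spectral projection of $|F_{p,\omega}(W_p)|$ on $[0,1/(4B)]$. Apply the identity, evaluated at $W_p$, to a unit vector $\xi$ in the range of $\Pi_{p,0}$. This gives
\[
1\le\tfrac14+\tfrac14+B^2\|\xi-\Pi_{p,\omega}\xi\|,
\]
and therefore $\|\Pi_{p,\omega}\Pi_{p,0}\|\le1-1/(8B^4)$.

By Markov's inequality, every $\omega$ outside a set of measure $O(1/D)$ is non-resonant for at least half of the primes $p\le D^A$. Choose $A$ so that this is at least $8B^4\log D$ primes. For $p\ne q$, the operator $W_p$ commutes with $W_q$ and $W_q^*$, since they come from commuting subgroups of $P_k(\A_f)$. So $\Pi_\omega=\prod_{p\le D^A}\Pi_{p,\omega}$ is a projection, and for these $\omega$,
\[
\|\Pi_\omega\Pi_0\|\le\prod_p\|\Pi_{p,\omega}\Pi_{p,0}\|\le1/D .
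\]
By \eqref{e:kernel}, $\|\varphi_\omega-\Pi_\omega\varphi_\omega\|\le\eps'$ for every $\omega$. Hence $|\langle\varphi_0,\varphi_\omega\rangle|\le1/D+\eps'$ outside the exceptional set.
\end{proof}

\section{Mass in the cusps}\label{s:cusp}

The space $X_k=\bX_k/K_f$ is a covering of $X$, and we give it the lifted measure. Its points are pairs $(L,V)$, with $L\in X$ and $V$ an $L$-rational subspace of dimension $k$. In these terms
\[
t(L,V)=k\log\covol L-n\log\covol(L\cap V).
\]
Put $y(L,V)=t(L,V)/(k(n-k))$, and let $\hgt(L)$ be the maximum of $1$ and of all $y(L,V)$ with $0<\dim V<n$. This function is proper on $X$, by Mahler's criterion.

Recall that $t(V)+t(V')\le t(V+V')+t(V\cap V')$, where $t=0$ for the trivial subspaces \cite{Gra}. For distinct $V,V'$ of dimension $k$, the strict concavity of $k(n-k)$ then gives
\begin{equation}\label{e:unique}
y(L,V)+y(L,V')\le2\Big(1-\frac1{k(n-k)}\Big)\hgt(L).
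\end{equation}

\begin{prop}\label{p:cusp}
There is $\eta=\eta(n)>0$ such that $\mu_\psi(\hgt\ge r)\ll e^{-\eta r}$ for every bounded, $L^2$-normalized Hecke eigenfunction $\psi$. Hecke limits are therefore probability measures satisfying the same bound.
\end{prop}

\begin{proof}
Let $\eta=\min(s_0,1/4)$ and $\Phi(r)=\eta(2r-\sqrt r)$. For integers $r\ge1$ put $w(r)=\mu_\psi(r\le\hgt<r+1)$. A lattice of height at least $r$, scaled to covolume one, has a non-zero vector of length $O(e^{-r/n})$. Such lattices have measure $O(e^{-r})$. As $\psi$ is bounded, $e^{\Phi(r)}w(r)$ attains its maximum at some $R$. It suffices to prove $R\ll1$, so assume $R$ is large.

Put $\beta=\Phi'(R)\in[\eta,2\eta]$. Since $\Phi''(r)=\eta r^{-3/2}/4$, maximality gives, for some $c>0$,
\begin{equation}\label{e:gauss}
e^{\beta(r-R)}w(r)\le w(R)\exp\big(-c(r-R)^2R^{-3/2}\big)\qquad(1\le r\le2R).
\end{equation}
Choose $k$ such that the lattices whose height lies in $[R,R+1)$ and is attained in dimension $k$ have mass at least $w(R)/n$. On $X_k$ define
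\[
\Omega_\theta=\{y\ge(1-\theta)R,\ \hgt\le(1+\theta)R\},\qquad
\tilde\varphi=w(R)^{-1/2}e^{\beta(y-R)/2}\psi .
\]
Fix $\theta=1/(10n^2)$ and let $\varphi=1_{\Omega_\theta}\tilde\varphi$. By \eqref{e:unique}, $\Omega_{2\theta}$ injects into $X$. Since $y\le\hgt$, \eqref{e:gauss} gives $\|\varphi\|^2\ll R$. By the choice of $k$, the mass of $\varphi$ on $\{R\le y<R+1\}$ is at least $1/n$.

On $\Omega'=\Omega_{2\theta}\setminus\Omega_{\theta/2}$ we have either $|\hgt-R|\ge\theta R/4$ or $\hgt-y\ge\theta R/4$. So \eqref{e:gauss} gives $\|1_{\Omega'}\tilde\varphi\|\ll e^{-c'\sqrt R}$ for some $c'>0$.

Let $s=\beta/(2k(n-k))\le s_0$. The function $\tilde\varphi$ satisfies $T^{(s)}_{p,j}\tilde\varphi=\lambda_{p,j}\tilde\varphi$ pointwise, with the eigenvalues of $\psi$, and $|\lambda_{p,j}|\le p^{n^2}$ trivially. Passing to a Hecke neighbor changes $y$ and $\hgt$ by $O(\log p)$. Hence for $p\le R^{2A}$,
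\[
(T^{(s)}_{p,j}-\lambda_{p,j})\varphi=[T^{(s)}_{p,j},1_{\Omega_\theta}]\,1_{\Omega'}\tilde\varphi ,
\]
which has norm at most $R^{O(1)}e^{-c'\sqrt R}$. Proposition \ref{p:anti}, with $\cK=L^2(\bX_k)$ and $D=R^2$, now gives
\[
1\ll R\,\big(R^{-2}+R^{O(1)}e^{-c'\sqrt R}\big).
\]
Thus $R\ll1$.
\end{proof}

\section{Entropy bounds}\label{s:entropy}

Let $a=\exp J$ be as in Theorem \ref{t:rigid}. Fix a small open neighborhood $B$ of the identity in $G$, and put $B_N=\bigcap_{|i|\le N}a^iBa^{-i}$.

\begin{prop}\label{p:bowen}
For each compact $\Omega\subset G$ there is $c>0$ such that
\[
\mu_\psi(\Gamma gB_N)\ll_\Omega e^{-cN}
\]
for all $g\in\Omega$, all $N$, and all bounded, $L^2$-normalized Hecke eigenfunctions $\psi$.
\end{prop}

\begin{proof}
Constants may depend on $\Omega$. Let $M=e^{\kappa N}$, with $\kappa>0$ small and $N$ large. Let $\Sigma$ be the set of integer matrices $\gamma$ with $0<|\det\gamma|\le(2M)^{4n}$ and $\gamma gB_N\cap gB_N\ne\emptyset$ in $G$. Put $J_g=gJg^{-1}$. Elements of $B_N$ commute with $J$ up to $O(e^{-N})$, so
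\[
\|\gamma\|\ll M^4,\qquad\|[\gamma,J_g]\|\ll M^4e^{-N}\qquad(\gamma\in\Sigma).
\]
The commutant $\cC\subset M_n(\Q)$ of $\Sigma$ is cut out by at most $n^2$ linear equations with integer coefficients of size $O(M^4)$. By Cramer's rule, $\cC$ has a basis of integer matrices of size $M^{O(1)}$, and there is $J'\in\cC\otimes\R$ with
\begin{equation}\label{e:J}
\|J'-J_g\|\le M^{O(1)}e^{-N}.
\end{equation}
Let $\mathcal V\subset M_n$ be the closed subvariety of matrices having an eigenvalue of algebraic multiplicity greater than $n/2$.

\emph{Case 1: $\cC\not\subset\mathcal V$.} Some combination of the basis with bounded integer coefficients lies outside $\mathcal V$. Let $\tilde H$ be the centralizer of its semisimple part. Then $\tilde H$ contains $\Sigma$ and satisfies Lemma \ref{l:rho}(i). The minimal polynomial of that semisimple part has non-zero discriminant of size $M^{O(1)}$, and $H$ is reductive over $\Z_p$ whenever $p$ does not divide this discriminant. So the set $\mathcal P$ of such primes in $[M,2M]$ has $|\mathcal P|\gg M/\log M$.

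The operator $T_1^*T_1-(1+p^{-1}+\dots+p^{1-n})$ involves only the type $(1,0,\dots,0,-1)$. Either it or $T_1$ has eigenvalue of modulus at least $1/2$ on $\psi$. Divide that operator by its eigenvalue and call the result $\mathsf T_p$. By \eqref{e:count} and Lemma \ref{l:rho},
\[
|\mathsf T_p|_H+|\mathsf T_p^*|_H\ll M^{-1/2},\qquad|\mathsf T_p\mathsf T_p^*|_H\ll1 .
\]
Let $\mathsf T=\sum_{p\in\mathcal P}\mathsf T_p$, and let $E$ be multiplication by the indicator function of $\Gamma gB_N$. A term of $\mathsf T\mathsf T^*$ that sends a point of $gB_N$ into $\Gamma gB_N$ is represented by an element of $\Sigma\subset\tilde H(\Q)$. The Schur test therefore gives
\[
|\mathcal P|^2\|E\psi\|^2=\|E\mathsf T\psi\|^2\le\|E\mathsf T\mathsf T^*E\|\ll|\mathcal P|+|\mathcal P|^2/M .
\]
Thus $\mu_\psi(\Gamma gB_N)\ll M^{-1/2}$.

\emph{Case 2: $\cC\subset\mathcal V$.} We show that a power of $a$ pushes $\Gamma gB_N$ into a cusp. By Wedderburn's theorem, some element of $\cC\otimes\C$ has simple spectrum on the sum of the distinct simple modules. As this element lies in $\mathcal V$, one simple module has multiplicity greater than $n/2$ in $\C^n$. It is one-dimensional and unique, so it is given by a character $\chi:\cC\to\Q$. On our basis, $\chi$ takes integer values of size $M^{O(1)}$.

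Let $\mathcal N$ be the radical of $\cC$, which is the kernel of the trace form. For some $l\ge0$, the module $W=\mathcal N^l\Q^n$ has $\chi$ as a quotient. Then $W'=(\ker\chi)W$ is a proper subspace of $W$. Both spaces are $\cC$-stable and are spanned by integer vectors of size $M^{O(1)}$. On $W/W'$ the matrix $J'$ acts by a scalar, which is $o(1)$ or $1+o(1)$ by \eqref{e:J}. Hence one of $W,W'$, say $W_0$ of dimension $d$, satisfies
\[
|n\vartheta-kd|\ge1/4,\qquad\text{where }\vartheta=\tr(J'|W_0).
\]
Since $\tr J'=k+o(1)$, this forces $0<d<n$.

The line $\Lambda^dW_0$ contains a non-zero integer vector of size $M^{O(1)}$, on which $e^{-iJ'}$ acts by $e^{-i\vartheta}$ for each integer $i$. Take $|i|=\lfloor\sqrt\kappa N\rfloor$, with $i$ of the same sign as $n\vartheta-kd$. By \eqref{e:J}, replacing $J'$ by $J_g$ causes an error $e^{O(|i|)}M^{O(1)}e^{-N}$, which is negligible for small $\kappa$. The point $\Gamma ga^i$ is the lattice $g^{-1}e^{-iJ_g}\Z^n$, and the image of $W_0$ in it has
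\[
t\ge i(n\vartheta-kd)-O(\log M)\gg\sqrt\kappa N .
\]
Since $B_Na^i\subset a^iB$, we get $\hgt(xa^i)\gg\sqrt\kappa N$ for all $x\in\Gamma gB_N$. Now apply Proposition \ref{p:cusp} to the Hecke eigenfunction $x\mapsto\psi(xa^{-i})$.
\end{proof}

\begin{cor}\label{c:entropy}
Almost every ergodic component of an $a$-invariant Hecke limit $\mu$ has positive entropy.
\end{cor}

\begin{proof}
The sets $xB_N$ are open, so Proposition \ref{p:bowen} holds for $\mu$. The injectivity radius at $x$ is at least $e^{-O(\hgt x)}$. Cut each set $\{r\le\hgt<r+1\}$ into $e^{O(r)}$ pieces whose diameter is a small multiple of this lower bound. The resulting partition has finite entropy, by Proposition \ref{p:cusp}. The atom of $x$ in its refinement over the times $|i|\le N$ lies in $xB_N$. The Shannon--McMillan--Breiman theorem gives the result.
\end{proof}

\section{Zariski density of Hecke returns}\label{s:dense}

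For a measure $\mu$ on $X$, let $\hat\mu$ be its $\Gamma$-invariant lift to $G$.

\begin{prop}\label{p:dense}
Let $\mu$ be a Hecke limit, and let $Q\subset G$ have $\hat\mu(Q)>0$. Then no proper algebraic $\Q$-subgroup $H$ of $\bG$ contains $\{\gamma\in\bG(\Q):\gamma Q\cap Q\ne\emptyset\}$.
\end{prop}

Subgroups of rational parabolics will be handled by Proposition \ref{p:anti}. The others need a local lemma.

\subsection{Irreducible subgroups}
Let $H\ne\bG$ be a $\Q$-subgroup that preserves no proper non-zero subspace of $\Q^n$. Then $H$ is reductive. The irreducible $\tilde H^\circ$-submodules of $\bar\Q^n$ all have the same dimension, because the sum of those of a given dimension is rational and $H$-stable. If this dimension is less than $n$, Lemma \ref{l:rho}(i) applies to $H^\circ$.

Otherwise we use the classical fact that an irreducible complex linear Lie algebra containing a matrix of rank one is $\mathfrak{sl}_n$ or $\mathfrak{sp}_n$, up to scalars \cite{GQS}. In all cases, then, either $\rho_{H^\circ}\le\rho/2$, or $n\ge4$ and $H$ is a form of $PGSp_n$.

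Call $p$ \emph{good} if it is large and splits completely in a fixed number field over which $H^\circ$ splits and each component of $H$ has a point. For such $p$, the group $H^\circ$ is split reductive over $\Z_p$, and $H_pL_0=H^\circ_pL_0$.

\begin{lem}\label{l:atom}
There is $c=c(H)>0$ with the following property. Let $p$ be good, let $\cK$ be a system over $H_p\backslash\bG(\Q_p)$, and let $E$ be the projection attached to $H_pK_p$. Then $\|Ev\|^2\le(1-c)\|v\|^2$ for every spherical Hecke eigenvector $v\in\cK$.
\end{lem}

\begin{proof}
Constants may depend on $H$. Assume $Ev\ne0$ and put $u=Ev/\|Ev\|$. It suffices to find a Hecke operator $T$ with
\begin{equation}\label{e:moments}
\|(1-E)Tu\|\gg1,\qquad\|T^*Tu\|\ll1 .
\end{equation}
Indeed, the spectral measure of $u$ for $T$ then has variance $\gg1$ and fourth moment $O(1)$. By Cauchy--Schwarz, an atom of mass $1-\eps$ would make the variance $O(\sqrt\eps)$. So all atoms have mass at most $1-c$, and $\|Ev\|^2=|\langle v,u\rangle|^2\le(1-c)\|v\|^2$.

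Write $\cK=\Ind\sigma$. Spherical vectors are $H_p$-equivariant $\sigma$-valued functions on homothety classes of lattices. The function $u$ is supported on $H_pL_0$, and $u(hL_0)=\sigma(h)u_0$ for a unit vector $u_0$. For any spherical $f$ we have $\langle f,u\rangle=\langle f(L_0),u_0\rangle$. In the symplectic case we may split $\sigma$, and assume that it either has no vector fixed by $Sp_n(\Q_p)$ or is trivial on that group. The last possibility is treated in Step 3.

\emph{Step 1: the upper bound holds for every bounded family $T$.} If $\rho_{H^\circ}\le\rho/2$, this is \eqref{e:count} applied to $(T^*T)^2$. In the symplectic case, write a cocharacter as $m=(x,-x)$ modulo constants. Short roots occur twice in $\mathfrak{gl}_n$ and long roots once, so
\begin{equation}\label{e:sp}
\rho_H(m)-\rho(m)/2=\sum|x_i| .
\end{equation}
Oh \cite[Thm.~1.1]{Oh} bounds the spherical matrix coefficients of $\sigma$ by the product of the Harish-Chandra functions of $PGL_2$ over any strongly orthogonal set of roots. The positive long roots form such a set, and give
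\[
|\langle\sigma(m(p))u_0,u_0\rangle|\le\prod_i(1+2|x_i|)\,p^{-|x_i|}.
\]
Inserting this in the count of \S\ref{s:count} cancels \eqref{e:sp}.

\emph{Step 2: the lower bound.} The variety $\bG/H$ is affine of positive dimension. So $H$ fixes a non-zero rational vector $w$ in some non-trivial irreducible representation of $\bG$. Let $m\in\Z^n$ be the highest weight; its entries sum to zero. Fix an integral form of the representation, which gives a $p$-adic norm with $\|w\|=1$. Define
\[
\mathsf b(gL_0)=\log_p\|g^{-1}w\|.
\]
This function is $H_p$-invariant and vanishes on $H_pL_0$. It extends to the building of $\bG(\Q_p)$, on each apartment by the formula
\[
\mathsf b(gp^xL_0)=\max_\chi\big(\langle\chi,x\rangle+\log_p\|(g^{-1}w)_\chi\|\big),
\]
where $\chi$ runs over the weights. All weights satisfy $|\chi|\le|m|$. So $\mathsf b$ is convex and $|m|$-Lipschitz.

For $\kappa\in K_p$, we have $\mathsf b(\kappa p^mL_0)=|m|^2$ whenever the highest weight coordinate of $\kappa^{-1}w$ is a unit. That coordinate is a fixed non-zero regular function of $\kappa$. So $\mathsf b=|m|^2$ on a proportion $1-O(1/p)$ of the sphere of type $m$.

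If $L'$ is such a point, then $L_0$ is the only point of $H_pL_0$ at distance $|m|$ from $L'$. For otherwise the midpoint of two such points would have $\mathsf b\le0$ and would be strictly closer to $L'$, by non-positive curvature. This contradicts the Lipschitz bound. (Compare Kempf's uniqueness argument \cite{Ke}.)

Take $T=S_m^*$, and let $E'\le1-E$ be the projection attached to $\{\mathsf b=|m|^2\}$. By this uniqueness,
\[
\|E'Tu\|^2=\langle(S_mE'S_m^*u)(L_0),u_0\rangle=1-O(1/p).
\]

\emph{Step 3: $\sigma$ is trivial on $Sp_n(\Q_p)$.} Take $T=p^{-1/2}T_1^*$. Since $n\ge4$, no sublattice of index $p$ in $L_0$ lies in $H_pL_0$, so $ETu=0$. Each superlattice of index $p$ of $L_0$ contains $p+1$ self-dual lattices. On these $u=u_0$, and $u$ vanishes on its other sublattices of index $p$. Hence $\|Tu\|^2\ge p^{-n}p^{n-1}(p+1)\ge1$. The types in $(T_1T_1^*)^2$ have $\sum|x_i|\le2$. So \eqref{e:count} and \eqref{e:sp} give $\|T^*Tu\|^2\ll1$.
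\end{proof}

\subsection{Proof of Proposition \ref{p:dense}}
Let $\mu=\lim\mu_{\psi_j}$. Pass to a subsequence along which the Hecke eigenvalues converge, as do the products $\langle f\cdot g\psi_j,g'\psi_j\rangle$ for all $f\in C_0(\bX)+\C$ and $g,g'\in\bG(\A_f)/K_f$. The limits define a non-negative Hermitian form on the span of the symbols $f\cdot gv$. Since $\mu$ is a probability measure, the completion is a system over $\bX$. In it $v$ is a $K_f$-fixed Hecke eigenvector, and $\langle fv,v\rangle=\mu(f)$ for functions $f$ on $X$.

Suppose that all returns of $Q$ lie in $H$. We may assume $Q$ compact. Let $\mathcal S$ be the image of $Q\times\bG(\A_f)$ in $\bX$. It is invariant, so $v'=1_{\mathcal S}v$ is a Hecke eigenvector. Moreover $\|1_{\Gamma Q}v'\|^2=\mu(\Gamma Q)>0$. By hypothesis, sending the class of $(g,g_f)\in Q\times\bG(\A_f)$ to $H(\Q)(g,g_f)$ is a well-defined equivariant Borel map
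\[
\mathcal S\longrightarrow H(\Q)\backslash\bG(\A).
\]

If $H$ preserves a proper non-zero rational subspace, this gives an equivariant map from $\mathcal S$ to some $\bX_k$. Proposition \ref{p:anti}, with $s=\eps=0$ and $D\to\infty$, shows that $v'=0$, a contradiction.

Otherwise we get equivariant maps to the spaces $H_p\backslash\bG(\Q_p)$, and hence commuting projections $E_p\ge1_{\Gamma Q}$. Each $E_p$ preserves $K_p$-invariance and commutes with $\bG(\Q_q)$ for $q\ne p$. Applying Lemma \ref{l:atom} successively at $l$ good primes gives
\[
\mu(\Gamma Q)\le\|E_{p_1}\cdots E_{p_l}v'\|^2\le(1-c)^l .
\]
As $l$ is arbitrary, this is again a contradiction.\qed

\section{The microlocal lift}

In this section we deduce Theorem \ref{t:all} from Theorem \ref{t:rigid}. Let $K=SO(n)$. Choose a basis $Z_i$ of $\fg$, consisting of symmetric and skew-symmetric matrices and orthonormal for $\tr(Z\,{}^tZ')$. Put $\Delta=-\sum Z_i^2$, and let $\Delta_K$ be the part of the sum over the skew-symmetric $Z_i$. The operator $\Delta-2\Delta_K$ is central in the enveloping algebra.

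\subsection{Reduction to one frequency scale}
Suppose Theorem \ref{t:all} fails. Then along a subsequence $\mu_{\psi_j}(f_0)\ge\int f_0\,dx+2\eps$, for some $\eps>0$ and some real $K$-finite $f_0\in C_c^\infty(X)$.

Multiplication by $f_0$ moves the spectrum of $\Delta_K^{1/2}$ by a bounded amount. Cut the line into intervals $I$ of a large fixed length $\ell$, and write $\psi_j=\sum_I\psi_{j,I}$ accordingly. For a suitable position of the cuts, the spectral mass within a bounded distance of them is $O_{f_0}(1/\ell)$. Then
\[
\langle f_0\psi_j,\psi_j\rangle=\sum_I\langle f_0\psi_{j,I},\psi_{j,I}\rangle+O_{f_0}(1/\ell).
\]
So we may replace $\psi_j$ by one normalized component and still have $\mu_{\psi_j}(f_0)\ge\int f_0\,dx+\eps$. Now $\psi_j$ is a $K$-finite cusp form. It and all its derivatives are bounded Hecke eigenfunctions.

Put $h=h_j=(1+\langle\Delta\psi_j,\psi_j\rangle)^{-1/2}$. Each $Z_i$ moves the spectrum of $\Delta_K^{1/2}$ by a bounded amount, and $\Delta_K\le\Delta$. Therefore $h^2\Delta=1+O(h)$ on the derivatives of $\psi_j$ of any fixed order. By induction, derivatives of order $d$ have norm $O_d(h^{-d})$. Applied to central elements, this gives $\|\nu_j\|\ll h^{-1}$. In particular $h\to0$.

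\subsection{The limit measure}
Let $\Op$ be the symmetrization map from polynomials in $\xi\in\fg$ to the enveloping algebra which sends the coordinate $\xi_l=\tr(Z_l\xi)$ to $-ihZ_l$. Then $\Op(q)^*=\Op(\bar q)$. On the vectors $\Op(q'')\psi_j$, and for $f\in C_c^\infty(X)+\C$, we have
\begin{gather*}
\Op(q)\Op(q')=\Op(qq')+O(h),\\
[\Op(q),f]=-ih\sum_l(Z_lf)\Op(\partial q/\partial\xi_l)+O(h^2).
\end{gather*}
Pass to a subsequence along which $h_j\nu_j$ converges and all the limits
\[
\Lambda(f,q)=\lim_j\langle f\Op(q)\psi_j,\psi_j\rangle
\]
exist. Then
\begin{equation}\label{e:pos}
\Lambda(f,|q|^2)=\lim_j\int f\,|\Op(q)\psi_j|^2dx ,
\end{equation}
and $\Lambda(f,\cdot)$ vanishes on multiples of $|\xi|^2-1$. By the spectral theorem and Proposition \ref{p:cusp}, $\Lambda$ is a probability measure on the product of $X$ with the unit sphere of $\fg$.

Let $\mu_\xi$ be its conditional measures on $X$. By differentiation of measures and the Weierstrass theorem, almost every $\mu_\xi$ is a limit of measures $\Lambda(\cdot,|q|^2)/\Lambda(1,|q|^2)$. So it is a Hecke limit, by \eqref{e:pos}.

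Let $C(\xi)=\tr\xi^{d+1}$. The operator $\Op(C)$ is central and symmetric, and acts on $\psi_j$ by $C(-ih\nu_j)+O(h)$. It follows first that almost every $\xi$ has eigenvalues $\lim(-ih_j\nu_j)$. It follows also that $\langle[\Op(C),f]\Op(q)\psi_j,\psi_j\rangle=0$. Dividing by $h$ and passing to the limit gives
\[
\int q(\xi)\,\frac{d}{ds}\Big|_{s=0}f\big(x\exp(s\xi^d)\big)\,d\Lambda(x,\xi)=0 .
\]
As $q$, $f$ and $d$ are arbitrary, almost every $\mu_\xi$ is invariant under the exponential of the matrix algebra $\R[\xi]$.

Suppose $\R[\xi]$ is a field. Since $\xi\ne0$ has trace zero, its eigenvalues are then $\pm ic$ with $c>0$ and equal multiplicities. This forces $\nu_j/\|\nu_j\|\to\nu_*$, which is excluded. So $\R[\xi]$ contains a non-zero nilpotent element or an idempotent other than $0$ and $1$. Such an idempotent is conjugate to one of the matrices $J$.

By Theorem \ref{t:rigid}, $\mu_\xi=dx$ for almost every $\xi$. Hence $\mu_{\psi_j}(f_0)\to\int f_0\,dx$, a contradiction.\qed

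\section{Measure rigidity}

It remains to prove Theorem \ref{t:rigid}. Let $\mu$ be a Hecke limit.

\subsection{Hecke saturation}
For $\gamma\in\bG(\Q)$, the measure $\gamma\hat\mu$ has finitely many $\Gamma$-translates, and their average descends to a finite measure on $X$. Let $\mu'$ be a probability measure which is a combination of all these measures with positive coefficients. It is invariant under every right translation that preserves $\mu$.

A set is $\hat\mu'$-null exactly when all its $\bG(\Q)$-translates are $\hat\mu$-null. So $\hat\mu'$ is quasi-invariant under $\bG(\Q)$, and Proposition \ref{p:dense} holds for $\hat\mu'$.

Call a connected subgroup $V\subset G$ \emph{generic at $g$} if $\Ad(g)\Lie V$ lies in no proper subalgebra of $\fg$ defined over $\Q$.

\begin{lem}\label{l:generic}
Let $V_g$ be a measurable family of non-trivial connected unipotent subgroups, with $V_{\gamma g}=V_g$ for all $\gamma\in\bG(\Q)$ and $\hat\mu'$-almost every $g$. Then $V_g$ is generic at $g$ for $\hat\mu'$-almost every $g$.
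\end{lem}

\begin{proof}
Let $\mathfrak h(g)$ be the smallest rational subalgebra containing $\Ad(g)\Lie V_g$. It takes countably many values, and $\mathfrak h(\gamma g)=\Ad(\gamma)\mathfrak h(g)$. If it equals $\mathfrak h$ on a set of positive measure, the returns of that set normalize $\mathfrak h$. By Proposition \ref{p:dense}, $\mathfrak h$ is an ideal, so $\mathfrak h=\fg$.
\end{proof}

\begin{lem}\label{l:ratner}
Let $\mu_0$ be a probability measure on $X$ invariant under a connected unipotent group $V$ which is generic at $\hat\mu_0$-almost every point. Then $\mu_0=dx$.
\end{lem}

\begin{proof}
By Ratner's theorem \cite{Ra}, almost every ergodic component is the invariant measure on a closed orbit $\Gamma gF$, with $F\supset V$ connected. We may take $V$ generic at $g$. By the Borel density theorem, the Zariski closure of the lattice $\Gamma\cap gFg^{-1}$ contains the unipotent group $gVg^{-1}$. This closure is defined over $\Q$, so it is $\bG$. Hence $\Lie F$ is a non-zero ideal, and the component is $dx$.
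\end{proof}

These two lemmas prove the unipotent case of Theorem \ref{t:rigid}.

\subsection{Leafwise measures}
Now let $\mu$ be $a$-invariant. The stable horospherical group of $a$ is the vector group $U=U_k(\R)$, on which $a$ acts by a scalar. We use the standard properties of leafwise measures \cite[\S\S6--7]{EL10}. Let $\ell_x$ be the leafwise measure of $\mu'$ along $U$, taken up to a scalar. On a conull set, $\ell_x$ has the identity in its support, $\ell_{xu}$ is the translate of $\ell_x$ by $u^{-1}$, and $\ell_{xa}$ is a fixed dilate of $\ell_x$.

If $\mu_1\ll\mu_2$ are finite $a$-invariant measures, their leafwise measures agree $\mu_1$-almost everywhere. Indeed the density is $a$-invariant, so by Hopf's argument it is constant along $U$-orbits off a null set. We apply this on finite covers of $X$. Taking $\gamma\hat\mu'\ll\hat\mu'$ gives
\begin{equation}\label{e:heckeinv}
\ell_{\Gamma\gamma g}=\ell_{\Gamma g}\qquad\text{for $\gamma\in\bG(\Q)$ and $\hat\mu'$-almost every $g$.}
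\end{equation}
Taking $\gamma\hat\mu\ll\hat\mu'$ and using Corollary \ref{c:entropy} shows that $\ell_x$ is non-trivial, hence infinite, $\mu'$-almost everywhere.

Let $V_x\ne0$ be the linear span of the support of $\ell_x$. Let $I_x\subset U$ be the closed group of translations which multiply $\ell_x$ by a scalar. Replacing $x$ by $xa$ dilates $I_x$, so by Poincar\'e recurrence $I_x$ is a linear subspace. The logarithm of the scalar is a linear form on $I_x$, which vanishes for the same reason.

The pair $(V_x,I_x)$ is invariant under $a$, under $U$ on a conull set, and under $\bG(\Q)$ by \eqref{e:heckeinv}. Disintegrate $\mu'$ according to its value $(V,I)$. Almost every conditional measure $\mu_0$ has the following properties.
\begin{enumerate}
\item[(a)] It is $a$-invariant, and its leafwise measures along $U$, and so along $V$, are the $\ell_x$. Hence it is $I$-invariant. It also satisfies \eqref{e:heckeinv}.
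\item[(b)] The group $V$ is generic at $\hat\mu_0$-almost every point, and so is $I$ if $I\ne0$.
\item[(c)] If $\hat\mu_0(Q)>0$, then $\gamma Q\cap Q\ne\emptyset$ for some $\gamma\ne1$ in $\bG(\Q)$.
\end{enumerate}
Property (b) is Lemma \ref{l:generic}. For (c), Proposition \ref{p:dense} with $H$ trivial says that $\bG(\Q)$ acts conservatively on $(G,\hat\mu')$. For an equivalent probability measure, conservativity means that the sum of the Radon--Nikodym derivatives diverges almost everywhere. This passes to the conditional measures over an invariant function.

\subsection{The low entropy method}
We use the following special case of a theorem of Einsiedler and Lindenstrauss \cite[Thm.~1.4]{EL08}, which is also recalled in \cite{EL19}.

\begin{thm}\label{t:EL}
Let $V\subset U$ be a non-zero subspace. Let $\mu_0$ be an $a$-invariant probability measure on $X$ whose leafwise measures along $V$ are almost surely infinite and not supported on a proper subspace. Then at least one of the following holds.
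\begin{enumerate}
\item Every conull set contains two points $x$ and $xu$, with $1\ne u\in U$, that have the same leafwise measure.
\item For every $\eps>0$ and every neighborhood $O$ of the identity in the centralizer $C_G(V)$, there are $\delta>0$ and a compact set of measure greater than $1-\eps$ such that any two $\delta$-close points $x,x'$ of this set with the same leafwise measure satisfy $x'\in xO$.
\end{enumerate}
\end{thm}

\begin{proof}[End of the proof of Theorem \ref{t:rigid}]
Apply Theorem \ref{t:EL} to a conditional measure $\mu_0$ satisfying (a)--(c), and suppose that (2) holds. Fix a compact set of measure greater than $1/2$. Take $\eps=1/2$, and take $O$ small compared with the injectivity radius on this set. We obtain a small set $Q\subset G$ with $\hat\mu_0(Q)>0$, on which \eqref{e:heckeinv} and (b) hold, and such that
\[
g,g'\in Q,\quad\ell_{\Gamma g}=\ell_{\Gamma g'}\quad\Longrightarrow\quad g^{-1}g'\in C_G(V).
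\]
By (c), there are $g\in Q$ and $\gamma\ne1$ with $\gamma g\in Q$. Then $\Ad\gamma$ fixes $\Ad(g)\Lie V$ pointwise. The fixed subalgebra of $\Ad\gamma$ is rational and proper, which contradicts (b).

So (1) holds. Since $\ell_{xu}$ is a translate of $\ell_x$, the element $u$ in (1) lies in $I$, and $I\ne0$. By (a), (b) and Lemma \ref{l:ratner}, $\mu_0=dx$. Hence $\mu'=dx$. Finally $\mu\ll\mu'$ is $a$-invariant and $dx$ is ergodic under $a$, so $\mu=dx$.
\end{proof}

This completes the proofs of Theorems \ref{t:maass} and \ref{t:all}.

\end{document}
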